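# Capacity and the sample complexity of testing for regression

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $m(x)=E(Y|X=x)$. We determine, up to a constant factor, how many observations are needed to test that $m$ lies in one given set of functions against the alternative that it lies in another. Apart from a uniform bound, the two sets are arbitrary. The errors have an unknown heteroscedastic law with a bounded second moment. The design is known, or has an unknown density bounded above and below. The answer is a capacity that depends only on $L^2$ distances, and it is explicit for parametric and linear null hypotheses under a known design. In particular, Ingster's $\chi^2$ lower bound is always attained up to a constant.

The proof rests on two results. The first turns any Gaussian statistic with a small second moment under the null and a large mean under the alternative into a test. The second carries every bounded statistic between the regression model and the white noise model, with the same mean and no larger variance. It needs no smoothness, and so applies where asymptotic equivalence fails.

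**Contents**

1. Introduction
2. General testing problem
3. Application of the general results to specific models

Appendix: Proofs

## 1. Introduction

Let $(X_i,Y_i)$, $i=1,\dots,n$, be independent copies of a pair $(X,Y)$ in $\mathbb R^d\times\mathbb R$, with regression function $m(x)=E(Y|X=x)$. We consider the problem of testing

$$H_0:m\in\mathcal M_0\qquad\text{against}\qquad H_1:m\in\mathcal M_1. \tag{1.1}$$

Van Keilegom, Sánchez Sellero and González Manteiga [32] treat a general family of null classes $\mathcal M_0$. It includes parametric, generalized linear and partial linear models, and the selection of variables. In order to gain power they apply empirical likelihood to the marked empirical process studied by [30], and they prove that the resulting test is valid and consistent. The question behind this work is how much power there is to be had. Given $\mathcal M_0$ and $\mathcal M_1$, what is the smallest $n$ for which any test can tell them apart?

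For estimation, the corresponding question has a general answer in terms of metric entropy ([23], [6], [35]). For testing, it has been answered one class at a time. In the Gaussian white noise model, rates are known for ellipsoids and Besov bodies ([18], [3]), convex cones ([33]), various orthosymmetric sets ([27], [20]) and some combinatorial classes ([1]). In regression, rates are known for smoothness classes; see [16], [15], [17], [12] and [24].

Two things have stood in the way of a general answer. First, lower bounds usually come from Ingster's method, which bounds the $\chi^2$ divergence of a mixture, while upper bounds come from a test designed for the class at hand. Nothing guaranteed that the two would meet. Second, white noise results are carried over to regression and density models by asymptotic equivalence ([8], [28], [29]). This requires smoothness above $d/2$, and it can fail at lower smoothness ([13], [9]).

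We remove both obstacles. In the simplest case our result reads as follows. Let the design be known, let $E(Y^2|X)\le1$, and test $m=0$ against $m\in A$, where $A$ is any set of functions bounded by $1/2$. Up to a universal factor, the sample size needed for error probabilities $\delta\le1/4$ is the smallest $n$ such that

$$\iint e^{\,n\langle h,h'\rangle}\,d\pi(h)\,d\pi(h')\ \ge\ 1/\delta\quad\text{for every probability measure $\pi$ on } A. \tag{1.2}$$

The inner product is that of $L^2$ of the design. The necessity of a condition of this type is Ingster's bound. Its sufficiency for every $A$ is, to our knowledge, new, even in the white noise model. So is the comparison of regression with white noise for arbitrary composite hypotheses.

The tools are classical. We use the Segal–Bargmann transform ([4]), the subharmonicity of the logarithm of an entire function, which [11] exploits in the same space, and Talagrand's transport inequality ([31], [7]). The comparison of models uses the Fock space structure shared by Gaussian and Poisson processes ([19], [22]). The closest earlier use of this structure that we know is [21], which compares low-degree likelihood ratios across exponential families at a fixed null. Unbiased estimation of polynomials has been used in each model separately for particular functionals ([10], [34]). Our ordering of experiments is related to the "less noisy" order of information theory ([25]), and the role of capacity recalls its role for hitting probabilities ([5]).

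Section 2 states the general results. Section 3 evaluates the capacity for several of the models in [32]. All proofs are collected in the Appendix.

## 2. General testing problem

Fix a probability measure $\nu$ on $\mathbb R^d$ and constants $0<f_-\le1\le f_+$ and $0\le b<1$. We assume:

- **(C1)** $X$ has a density $f$ with respect to $\nu$, and $f_-\le f\le f_+$.
- **(C2)** $|m|\le b$ and $E(Y^2|X)\le1$.

Other centres and scales are handled by replacing $Y$ with $(Y-m_0(X))/\sigma$ for a known function $m_0$ and constant $\sigma$. Put

$$\kappa_-=f_-(1-b),\qquad \kappa_+=f_+(1+b).$$

We take as parameter the pair $\mu=(f,fm)$, an element of the Hilbert space $\mathbb H=L^2(\nu)\times L^2(\nu)$. Let $\mathcal P_\mu$ be the set of all laws of $(X,Y)$ that satisfy (C1)–(C2) and have parameter $\mu$. It contains exactly one law with $Y\in\{-1,1\}$, which we call the *binary law*. Our lower bounds use only binary laws, so the results also hold when $Y$ is known to be binary or to lie in $[-1,1]$.

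The hypotheses are two arbitrary non-empty sets $\mathcal S_0,\mathcal S_1$ of parameters. Let $n(\delta)$ be the smallest $n$ for which some test has both error probabilities at most $\delta$, uniformly over $\mu\in\mathcal S_0\cup\mathcal S_1$ and $P\in\mathcal P_\mu$. Tests may be randomized, and $n(\delta)=\infty$ if there is no such test. A known design corresponds to $f\equiv1$. In that case the first component of $\mu$ carries no information, and we identify $\mu$ with $m$.

In the *white noise model with intensity $t$* one observes a Gaussian process $W(a)$, $a\in\mathbb H$, with mean $\langle a,\mu\rangle$ and covariance $\langle a,a'\rangle/t$. Write $G^t_\mu$ for its law and $G^t_\pi=\int G^t_\mu\,d\pi(\mu)$. For fixed $t$ these laws are mutually absolutely continuous. Define the *capacity* of the testing problem by

$$\frac1{\mathcal C_t}=\inf_{\pi_0,\pi_1}\int\Big(\frac{dG^t_{\pi_1}}{dG^t_{\pi_0}}\Big)^2dG^t_{\pi_0}, \tag{2.1}$$

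where $\pi_j$ ranges over the finitely supported probability measures on $\mathcal S_j$. By the data processing inequality, $\mathcal C_t$ is non-increasing in $t$. Put

$$\tau(\delta)=\inf\{t>0:\mathcal C_t\le\delta\}.$$

When $\mathcal S_0=\{\mu_0\}$, the Gaussian integral in (2.1) can be computed. It gives $\mathcal C_t=\operatorname{Cap}_t(\mathcal S_1-\mu_0)$, where

$$\operatorname{Cap}_t(A)=\Big[\inf_\pi\iint e^{\,t\langle h,h'\rangle}\,d\pi(h)\,d\pi(h')\Big]^{-1} \tag{2.2}$$

is the capacity of $A$ for the exponential kernel. Our main result is the following.

**Theorem 2.1.** *Assume (C1)–(C2). There is a constant $c>0$, depending only on $\kappa_-$ and $\kappa_+$, such that for all $\mathcal S_0,\mathcal S_1$ and all $0<\delta\le1/4$,*

$$c\,\tau(\delta)\ \le\ n(\delta)\ \le\ 96\,\kappa_+\,\tau(\delta).$$

Note that $\mathcal C_t$ depends only on the distances between the points of $\mathcal S_0\cup\mathcal S_1$. Hence two problems with isometric hypotheses need the same number of observations up to a constant, whatever their covariates, dimension or smoothness. Adaptive testing is covered too, since $\mathcal S_1$ may be a union of classes, each with its own separation from the null.

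The theorem combines two results. The first concerns the white noise model alone. Let $r(t)$ be the minimax value of the larger of the two error probabilities in that model.

**Theorem 2.2.** *For any non-empty subsets $\mathcal S_0,\mathcal S_1$ of a separable Hilbert space, any $t>0$ and any integer $k\ge1$,*

$$\mathcal C_t\le\frac{r(t)}{(1-r(t))^2}\qquad\text{and}\qquad r(4kt)\le\mathcal C_t^{\,k/2}.$$

The first inequality is the usual $\chi^2$ bound, and the content lies in the second. By duality, a small capacity yields a statistic with second moment at most one under the null and a large mean under the alternative. This does not give a test, because the large mean may come from a rare event. We extend the mean of the statistic to an entire function of the parameter. Subharmonicity shows that the logarithm of its modulus is large on average, and the transport inequality turns that average into a bound that holds with high probability.

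Some change of intensity is unavoidable. For $K$ orthonormal alternatives, the capacity drops at $t\sim\log K$, whereas detection becomes possible at $t\sim2\log K$ (see [18]).

The second result compares the two models. A *Poisson sample of size $s$* consists of $N_s$ observations, where $N_s$ is an independent Poisson variable with mean $s$.

**Theorem 2.3.** *Assume (C1)–(C2) and let $s>0$.*

*(a) For every bounded statistic $\psi$ of the white noise model with intensity $s/\kappa_+$, there is a statistic $\phi$ of the Poisson sample of size $s$ such that*

$$E_P\,\phi=E_\mu\psi,\qquad \operatorname{Var}_P\phi\le\operatorname{Var}_\mu\psi\qquad\text{for all $\mu$ and all }P\in\mathcal P_\mu.$$

*(b) For every bounded statistic $\phi$ of the Poisson sample of size $s$, there is a statistic $\psi$ of the white noise model with intensity $s/\kappa_-$ such that*

$$E_\mu\psi=E_P\,\phi,\qquad \operatorname{Var}_\mu\psi\le\operatorname{Var}_P\phi\qquad\text{for all $\mu$, where $P$ is the binary law in }\mathcal P_\mu.$$

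No normal approximation is involved. The correspondence sends Gaussian exponentials to the products

$$\ell_a=\prod_{i=1}^{N_s}\Big(1+\frac{a_1(X_i)+a_2(X_i)Y_i}{s}\Big),\qquad a=(a_1,a_2)\in\mathbb H. \tag{2.3}$$

These are dual empirical likelihoods in the sense of [26]. The statistic of [32] maximizes such products over a restricted family of directions. Theorem 2.3 shows that their linear combinations can do whatever can be done in white noise.

The same comparison applies to estimation. Let $\Psi$ map a set $\mathcal S$ of parameters into the unit ball of a separable Hilbert space. Let $R_n$ and $R^G(t)$ be the minimax risks over $\mathcal S$ for estimating $\Psi(\mu)$ under squared norm loss, from $n$ observations and from white noise with intensity $t$ respectively.

**Corollary 2.4.** *Assume (C1)–(C2). For all $n$ and $s$,*

$$R_n\le R^G(s/\kappa_+)+P(N_s>n),\qquad R^G(s/\kappa_-)\le R_n+P(N_s<n).$$

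With $s=n\mp n^{2/3}$ the Poisson terms are $O(e^{-cn^{1/3}})$. Thus polynomial minimax rates always agree in the two models. If $\kappa_+/\kappa_-\to1$, the two intensities are $n(1+o(1))$, so that exact constants carry over whenever $R^G$ is insensitive to such a change.

Neither of two features of the model can be dropped.

- *The bound $b<1$.* Testing $m\equiv1$ against $m\equiv1-\varepsilon$ needs $O(\varepsilon^{-1})$ observations, while $\tau(1/4)\asymp\varepsilon^{-2}$.
- *The unspecified error law.* If the errors are known to be $N(0,1/2)$, then $EY^2$ reveals $\|m\|$. The set $\{m:\|m\|\ge1/4,\ |m|\le1/2\}$ is then detectable, although its capacity is one for every $t$ when $\nu$ has no atoms.

We make no claim that the optimal tests can be computed efficiently.

## 3. Application of the general results to specific models

For a general composite null, (2.1) is a convex minimization involving Gaussian mixtures. We now show that it often reduces to the explicit quantity (2.2). In Sections 3.1–3.3 the design is known, (C2) is assumed, and $0<\delta\le1/4$. We write

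$$\tau(A,\delta)=\inf\{t>0:\operatorname{Cap}_t(A)\le\delta\}.$$

### 3.1. Parametric models

Let $\mathcal M_0=\{\gamma(\cdot,\theta):\theta\in\Theta\}$, and let $\mathcal M_1$ be arbitrary. We need one condition.

**(P1)** For every $\rho>0$, each $L^2(\nu)$ ball of radius $\rho$ in $\mathcal M_0$ is covered by $K$ such balls of radius $\rho/2$.

This holds when $\Theta\subset\mathbb R^p$ and $\|\gamma(\cdot,\theta)-\gamma(\cdot,\theta')\|\asymp|\theta-\theta'|$. It therefore covers regular nonlinear and generalized linear models.

**Theorem 3.1.** *Assume (P1). Then, with constants depending only on $b$ and $K$,*

$$n(\delta)\asymp\sup_{m_0\in\mathcal M_0}\tau(\mathcal M_1-m_0,\delta).$$

Checking a parametric model is thus as hard as checking its least favourable member, against any class of alternatives.

### 3.2. Selection of variables and partial linear models

Let $\mathcal L$ be a closed subspace of $L^2(\nu)$, and split the covariates as $x=(w,z)$. The selection of variables corresponds to the subspace of functions $g(w)$. The partial linear model corresponds to the closed span of the functions $\theta^tz+g(w)$. Additive models are another example.

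**Theorem 3.2.** *Let $\mathcal M_0\subset\mathcal L$, $A\subset\mathcal L^\perp$ and $\mathcal M_1=\{g+h:g\in\mathcal M_0,\ h\in A\}$. Then $\mathcal C_t=\operatorname{Cap}_t(A)$. Hence $n(\delta)\asymp\tau(A,\delta)$, with constants depending only on $b$.*

The class $\mathcal M_0$ does not appear in the answer. Under a known design the nuisance function costs only a constant factor, even when it is merely bounded and measurable.

### 3.3. Single index alternatives

When a compact group of isometries acts transitively on $A$, the infimum in (2.2) is given by the invariant measure, and the sample complexity can be read off from one integral. As an example, let $\nu=N(0,I_d)$ with $d\ge2$, and test $m=0$ against

$$A=\{x\mapsto g(\beta^tx):|\beta|=1\},$$

where $g$ is a given non-zero function with $|g|\le b$. Let $c_j$ be the square of the $j$th coefficient of $g$ in the orthonormal Hermite basis, and put $R(u)=\sum_{j\ge0}c_ju^j$.

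**Theorem 3.3.** *With constants depending only on $b$,*

$$\frac1{n(1/4)}\ \asymp\ c_0+\frac{c_1}{\sqrt d}+\frac1d\,\sup_{1/2\le u<1}\frac{R(u)}{\log\{1/(1-u)\}}.$$

The constants are uniform in the link and in the dimension. For instance, $g(x)=\varepsilon\sin(\omega x)$ with $\omega\ge2$ has $R(u)=\varepsilon^2e^{-\omega^2}\sinh(\omega^2u)$, so that

$$n(1/4)\asymp\varepsilon^{-2}\min\{\sqrt d\,\omega^{-2}e^{\omega^2},\ d\log\omega\}.$$

### 3.4. Unknown design

An unknown rough design can change minimax rates; see [2] for a recent example in variance estimation. Under (C1)–(C2), Theorem 2.1 and Corollary 2.4 identify the price exactly, up to a constant factor in the sample size. The problem is as hard as the Gaussian one in which $f$ and $fm$ are observed in independent white noises. We do not have a formula as explicit as (2.2) in this case.

### 3.5. Other models

Taking $b=0$ gives the density model. All the results of Section 2 therefore hold for independent observations from any family of densities bounded above and below with respect to a common probability measure.

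In particular, consider testing the simple hypothesis $P=\nu$ against any set $\mathcal F$ of such densities. The sample complexity is of order $\tau(\mathcal F-1,\delta)$. Corollary 2.4 likewise transfers white noise results on the estimation of functionals to these density models, at every level of smoothness.

## Appendix: Proofs

We first derive Theorem 2.1 from Theorems 2.2 and 2.3, whose proofs are independent of it and of each other.

**Proof of Theorem 2.1.**
Suppose that a test with values in $[0,1]$ has error probabilities at most $\eta$ in one of the two models. Its mean squared distance to the indicator of $H_1$ is then at most $\eta$. By Theorem 2.3 the same holds for the corresponding statistic in the other model. Rejecting when that statistic exceeds $1/2$ gives error probabilities at most $4\eta$.

*Upper bound.* Let $\mathcal C_t\le\delta$. Every parameter satisfies $\|\mu\|^2\le\kappa_+$. Taking point masses in (2.1) gives $\mathcal C_t\ge e^{-4\kappa_+t}$. Hence $s=32\kappa_+t$ satisfies $s\ge8\log(1/\delta)$.

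Theorem 2.2 with $k=8$ gives $r(32t)\le\delta^4$. So there is a test based on a Poisson sample of size $s$ with errors at most $4\delta^4$. (The proof of Theorem 2.2 shows that its bound is attained by a test.) Since $P(N_s>3s)\le e^{-s}\le\delta^8$, this test can be run with $\lfloor3s\rfloor$ observations, with errors at most $4\delta^4+\delta^8\le\delta$. Thus $n(\delta)\le96\kappa_+t$.

*Lower bound.* Suppose that a test based on $n\ge1$ observations has errors at most $\delta$. The binary law has density $f(x)(1+ym(x))\in[\kappa_-,\kappa_+]$ with respect to the product of $\nu$ and the uniform law on $\{-1,1\}$. Hence $1-\delta\le(\kappa_+/\kappa_-)^n\delta$, and so $\log(1/\delta)\le Cn$.

For $\delta\le1/4$ we have $4\delta(1-\delta)\le\delta^{1/5}$. A majority vote over 41 independent repetitions therefore has errors at most $\{4\delta(1-\delta)\}^{41/2}\le\delta^4$. Put $s=82n+32\log(1/\delta)$. Then $P(N_s<41n)\le e^{-s/8}\le\delta^4$, and we obtain a test on the Poisson sample with errors at most $2\delta^4$.

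It follows that $r(s/\kappa_-)\le8\delta^4\le\delta/8$. The first inequality of Theorem 2.2 gives $\mathcal C_{s/\kappa_-}\le\delta$, so $\tau(\delta)\le s/\kappa_-\le Cn$. ∎

**Proof of Theorem 2.2.**
Let $\psi$ be a test with errors at most $r$, and let $J$ be the integral in (2.1). By the Cauchy–Schwarz inequality,

$$(1-r)^2\le(E_{\pi_1}\psi)^2\le J\,E_{\pi_0}\psi^2\le Jr.$$

This proves the first inequality.

The second is trivial if $\mathcal C_t=1$. Otherwise fix $L>1$ with $L^2<1/\mathcal C_t$. We construct a test with errors at most $L^{-k}$.

The tests form a weak\* compact subset of $L^\infty(G_0^{4kt})$, and each constraint on an error probability is weak\* closed. It therefore suffices to treat finite subsets of $\mathcal S_0$ and $\mathcal S_1$, and passing to subsets can only decrease $\mathcal C_t$. The same compactness lets $L^2$ increase to $1/\mathcal C_t$ at the end.

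So let both sets be finite. After restricting to their span and multiplying by $\sqrt t$, they lie in some $\mathbb R^q$. The observation with intensity $t$ is then $\mu+Z$, and the one with intensity $4t$ is $\mu+Z/2$, where $Z\sim N(0,I_q)$.

*Step 1: duality.* If $p_0,p_1$ are the densities of the two mixtures, then

$$\int p_1^2/p_0=\sup_\varphi\int(2\varphi p_1-\varphi^2p_0),$$

where the supremum is over bounded measurable real $\varphi$. The last integral is concave in $\varphi$. It is affine and continuous in $(\pi_0,\pi_1)$, which ranges over a compact convex set. By the minimax theorem [14], the infimum and the supremum may be exchanged. Hence there is a bounded $\varphi$ with $2\alpha-v\ge L^2$, where

$$\alpha=\min_{\mu\in\mathcal S_1}E\varphi(\mu+Z),\qquad v=\max_{\mu\in\mathcal S_0}E\varphi(\mu+Z)^2.$$

Both numbers are positive, and $\alpha^2\ge v(2\alpha-v)\ge vL^2$. After dividing $\varphi$ by $\sqrt v$,

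$$E\varphi(\mu+Z)^2\le1\quad(\mu\in\mathcal S_0),\qquad E\varphi(\mu+Z)\ge L\quad(\mu\in\mathcal S_1). \tag{A.1}$$

*Step 2: the test statistic.* For $w\in\mathbb C^q$ put

$$F(w)=(2\pi)^{-q/2}\int\varphi(x)\exp\Big\{-\tfrac12\sum_j(x_j-w_j)^2\Big\}dx.$$

This function is entire, and $|F(w)|\le\|\varphi\|_\infty e^{|\operatorname{Im}w|^2/2}$. For real $\mu$ we have $F(\mu)=E\varphi(\mu+Z)$.

Let $Z'$ be an independent copy of $Z$, and let $\xi=(Z+iZ')/\sqrt2$. The monomials $\xi^\beta$ are orthogonal, with $E|\xi^\beta|^2=\beta!$. This has two consequences.

First, let $\varphi(\mu+\cdot)=\sum_\beta d_\beta H_\beta$ be the expansion in monic Hermite polynomials, for which $EH_\beta(Z)^2=\beta!$. Their generating function gives $F(\mu+w)=\sum_\beta d_\beta w^\beta$. Therefore

$$E|F(\mu+\xi)|^2=E\varphi(\mu+Z)^2\qquad(\mu\in\mathbb R^q). \tag{A.2}$$

Second, the Cauchy–Schwarz inequality applied to the power series of an entire function $h$ gives

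$$|h(w)|^2\le e^{|w|^2}E|h(\xi)|^2. \tag{A.3}$$

Now define, for $y\in\mathbb C^q$,

$$T(y)=E|F(y+\xi'/\sqrt2)|^2,$$

where $\xi'$ is an independent copy of $\xi$. Given the observation $\mu+Z/2$, we add the artificial noise $iZ'/2$ and compute

$$T_*=T(\mu+z/2),\qquad z=Z+iZ'.$$

Since $z/2+\xi'/\sqrt2$ has the law of $\xi$, (A.1) and (A.2) show that

$$E\,T_*\le1\qquad(\mu\in\mathcal S_0). \tag{A.4}$$

*Step 3: the lower tail under the alternative.* Let $\mu\in\mathcal S_1$ and $\varepsilon>0$. Identify $\mathbb C^q$ with $\mathbb R^{2q}$, so that $z$ is a standard Gaussian vector. Put

$$g(w)=\log\big(|F(\mu+w/2)|^2+\varepsilon\big).$$

This function is continuous, bounded below and of at most quadratic growth. For each $w$, the map $\zeta\mapsto g(\zeta w)$ is subharmonic on $\mathbb C$. The law of $z$ is invariant under multiplication by unit complex numbers. Averaging over the unit circle and using (A.1) gives

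$$E\,g(z)\ge g(0)\ge\log L^2. \tag{A.5}$$

Next apply (A.3) to $h(w)=F(y+w/\sqrt2)$. This gives $|F(y+u)|^2\le e^{2|u|^2}T(y)$ for all $y$ and $u$. With $y=\mu+z/2$ and $u=(w-z)/2$ we get

$$-\log(T_*+\varepsilon)\le\inf_w\big\{-g(w)+\tfrac12|w-z|^2\big\}. \tag{A.6}$$

The dual form [7] of Talagrand's inequality [31] states that, for a standard Gaussian vector $z$ and a bounded continuous function $h$,

$$E\exp\Big(\inf_w\big\{h(w)+\tfrac12|w-z|^2\big\}\Big)\le\exp\big(Eh(z)\big).$$

Apply it to $h=\max(-g,-j)$, which is at least $-g$, and let $j\to\infty$. By (A.5) and (A.6), $E(T_*+\varepsilon)^{-1}\le L^{-2}$. Letting $\varepsilon\to0$ gives

$$E\,T_*^{-1}\le L^{-2}\qquad(\mu\in\mathcal S_1). \tag{A.7}$$

*Step 4: conclusion.* By randomization, an observation with intensity $4kt$ can be split into $k$ independent observations with intensity $4t$. Compute $T_*$ from each of them, and reject when the product of the $k$ values exceeds $L^k$. By Markov's inequality, (A.4) and (A.7), both error probabilities are at most $L^{-k}$. ∎

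**Proof of Theorem 2.3.**
Let $t$ denote the intensity of the white noise. For bounded $a\in\mathbb H$, let $\ell_a$ be as in (2.3), and put

$$e_a=\exp\{W(a)-\|a\|^2/(2t)\},\qquad D_a=a_1(X)+a_2(X)Y.$$

Note that $E_PD_a=\langle a,\mu\rangle$. The Gaussian and Poisson generating functions give

$$E_\mu e_a=E_P\ell_a=e^{\langle a,\mu\rangle},$$

$$E_\mu e_ae_{a'}=e^{\langle a+a',\mu\rangle}\,e^{\langle a,a'\rangle/t},\qquad E_P\ell_a\ell_{a'}=e^{\langle a+a',\mu\rangle}\,e^{E_P(D_aD_{a'})/s}.$$

Moreover,

$$E_PD_a^2=\int\big\{a_1^2+2ma_1a_2+E(Y^2|X=x)\,a_2^2\big\}f\,d\nu\le\kappa_+\|a\|^2,$$

and for the binary law $E_PD_a^2\ge\kappa_-\|a\|^2$.

If $B$ and $B'-B$ are positive semidefinite kernels, then so is $e^{B'}-e^{B}=e^B(e^{B'-B}-1)$, by the Schur product theorem. Consider finite linear combinations $\psi=\sum_j\lambda_je_{a_j}$ and $\phi=\sum_j\lambda_j\ell_{a_j}$ with the same coefficients. They have the same mean, and

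$$E_P\phi^2\le E_\mu\psi^2\qquad\text{if }t=s/\kappa_+, \tag{A.8}$$

$$E_\mu\psi^2\le E_P\phi^2\qquad\text{if $t=s/\kappa_-$ and $P$ is binary.} \tag{A.9}$$

It remains to pass to general statistics in a way that does not depend on the parameter.

(a) Write $G_\mu=G_\mu^t$, and let $G_0$ be the centred law. The Wiener–Itô expansion under $G_0$ (see [19]) assigns to each $\psi\in L^2(G_0)$ symmetric kernels

$$F_k\in\mathbb H^{\otimes k}=L^2\big(\nu^k;(\mathbb R^2)^{\otimes k}\big),\qquad k\ge0.$$

Each map $\psi\mapsto F_k$ is linear and continuous. We normalize it so that $e_a$ has kernels $a^{\otimes k}$. With $V_i=(1,Y_i)$, define

$$\phi=\sum_{I\subset\{1,\dots,N_s\}}s^{-|I|}\Big\langle F_{|I|}\big((X_i)_{i\in I}\big),\ \bigotimes_{i\in I}V_i\Big\rangle. \tag{A.10}$$

This sum is finite, does not involve $\mu$ or $P$, and equals $\ell_a$ when $\psi=e_a$.

Fix $\mu$ and $P\in\mathcal P_\mu$. The span of the $e_a$ is dense in $L^2(G_0+G_\mu)$. Indeed, a function orthogonal to it defines a finite signed measure all of whose finite-dimensional Laplace transforms vanish.

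Given a bounded $\psi$, choose $\psi_j$ in this span converging to $\psi$ in $L^2(G_0+G_\mu)$. Let $\phi_j$ be the corresponding statistics (A.10). The kernels of $\psi_j$ converge to those of $\psi$, and the law of $X$ is absolutely continuous with respect to $\nu$. Hence $\phi_j\to\phi$ in $P$-probability. By (A.8), the sequence $\phi_j$ is Cauchy in mean square, so it converges to $\phi$ in mean square. The equality of means and the inequality (A.8) pass to the limit.

(b) Averaging over the orderings of the sample preserves the mean of $\phi$ and does not increase its variance. We may thus assume that $\phi$ is symmetric. Let $Q_\mu$ be the law of the Poisson sample under the binary law, and let $\mu^\circ=(1,0)$. Inequality (A.9) also holds at $\mu^\circ$.

The span of the $\ell_a$ is dense among the symmetric functions in $L^2(Q_{\mu^\circ}+Q_\mu)$. To see this, note that $1+D_a/s$ ranges over all bounded functions on $\mathbb R^d\times\{-1,1\}$. A symmetric function orthogonal to the span defines symmetric signed measures $\Lambda_k$ on the samples of size $k$, with summable total variations. They satisfy

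$$\sum_k\zeta^k\int h^{\otimes k}\,d\Lambda_k=0\qquad\text{for all }|\zeta|\le1\text{ and }|h|\le1.$$

Each term therefore vanishes, and $\Lambda_k=0$ by polarization.

By (A.9) at $\mu^\circ$, the map $\ell_a\mapsto e_a$ extends to a linear contraction from the symmetric functions in $L^2(Q_{\mu^\circ})$ to $L^2(G_{\mu^\circ})$. Let $\psi$ be the image of $\phi$.

Given $\mu$, choose $\phi_j$ in the span converging to $\phi$ in $L^2(Q_{\mu^\circ}+Q_\mu)$. Their images $\psi_j$ converge to $\psi$ in $L^2(G_{\mu^\circ})$, and hence in $G_\mu$-probability. By (A.9) they are Cauchy in $L^2(G_\mu)$. The conclusion follows as in (a). ∎

**Proof of Corollary 2.4.**
Projecting an estimator onto the unit ball does not increase its loss, so we may restrict attention to bounded estimators. Apply Theorem 2.3 to each coordinate in an orthonormal basis. Biases are preserved and variances do not increase, so the risk does not increase.

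To pass between a Poisson sample and a sample of size $n$, discard surplus observations, and return $0$ when there are too few. The loss on that event is at most one. ∎

**Proof of Theorem 3.1.**
The lower bound follows from Theorem 2.1 by restricting the null to one point.

For the upper bound, let $t$ exceed the supremum in the statement, and put $\rho^2=\log(1/\delta)/(16t)$. We work in the white noise model, and first estimate the null function as in [23] and [6].

Let $\mathcal N$ be a maximal $\rho/4$-separated subset of $\mathcal M_0$. It is finite by (P1). Let $\hat m$ maximize the likelihood over $\mathcal N$, based on an observation with intensity $t'$.

Suppose that $m_0\in\mathcal M_0$ is true, and take $m'\in\mathcal N$ with $\|m'-m_0\|\le\rho/4$. Consider a point of $\mathcal N$ at distance $x>\rho$ from $m_0$. Its likelihood is at least that of $m'$ with probability at most

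$$\exp\{-t'(x-\rho/4)^2/8\}\le\exp(-t'x^2/16).$$

By (P1), at most $K^{j+5}$ points of $\mathcal N$ lie within $2^{j+1}\rho$ of $m_0$. Hence

$$P(\|\hat m-m_0\|>\rho)\le\sum_{j\ge0}K^{j+5}\,\delta^{\,4^jt'/(256t)}\le\delta^4$$

when $t'=C_Kt$ and $C_K$ is large enough.

For each $m''\in\mathcal N$, Theorem 2.2 with $k=32$ gives a test of $m''$ against $\mathcal M_1$, with intensity $128t$ and errors at most $\delta^{16}$. Apply the test indexed by $\hat m$ to an independent observation. Its type II error is at most $\delta^{16}$. On the event $\|\hat m-m_0\|\le\rho$, the Cauchy–Schwarz inequality bounds its conditional type I error by

$$\big(\delta^{16}e^{128t\rho^2}\big)^{1/2}=\delta^4.$$

Thus $r((C_K+128)t)\le2\delta^4$. The first inequality of Theorem 2.2 gives $\tau(\delta)\le(C_K+128)t$, and Theorem 2.1 completes the proof. ∎

**Proof of Theorem 3.2.**
Fix $g\in\mathcal M_0$, and restrict the hypotheses to $\{g\}$ and $g+A$. This shows that $\mathcal C_t\ge\operatorname{Cap}_t(A)$.

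Conversely, restrict the observation to $\mathcal L^\perp$. Every null mixture becomes the centred law, and every alternative mixture becomes a mixture over $A$. The restriction does not increase the integral in (2.1), so $\mathcal C_t\le\operatorname{Cap}_t(A)$. Now apply Theorem 2.1. ∎

**Proof of Theorem 3.3.**
By Mehler's formula, the inner product of the functions indexed by $\beta$ and $\beta'$ is $R(\beta^t\beta')$. The kernel $\exp\{tR(\beta^t\beta')\}$ is continuous, positive semidefinite and rotation invariant. The double integral in (2.2) is therefore convex and invariant as a function of $\pi$, and its infimum is its value at the uniform measure. So

$$1/\operatorname{Cap}_t(A)=Ee^{tR(U)},$$

where $U$ is the first coordinate of a uniform point on the sphere. Let $\Delta$ be the right-hand side in the statement. By Theorem 2.1 it suffices to show that $Ee^{tR(U)}$ is below $4$ when $t\Delta$ is a small universal constant, and above $4$ when $t\Delta$ is a large one.

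Put $S=-d\log(1-U^2)$, so that $S\ge dU^2$. Since $U^2$ has the Beta$(\frac12,\frac{d-1}2)$ law, $Ee^{S/8}$ is bounded uniformly in $d\ge2$. If $|U|\le1/2$, then

$$R(U)\le c_0+c_1|U|+4U^2R(1/2)\le C\Delta(1+S).$$

If $|U|>1/2$, then

$$R(U)\le R(|U|)\le\Delta\,d\log\{1/(1-|U|)\}\le C\Delta S.$$

By Jensen's inequality, $Ee^{tR(U)}<4$ when $t\Delta$ is small.

Conversely, the coefficients $c_j$ and all moments of $U$ are non-negative. Hence $Ee^{tR(U)}$ is at least $e^{tc_0}$, and at least $Ee^{tc_1U}\ge1+t^2c_1^2/(2d)$.

Finally let $1/2\le u<1$ and $\eta=\sqrt{2(1-u)}$. The sphere is covered by at most $(3/\eta)^d$ caps of Euclidean radius $\eta$. So $P(U\ge u)\ge(\eta/3)^d\ge(1-u)^{Cd}$, and

$$Ee^{tR(U)}\ge\exp\big[tR(u)-Cd\log\{1/(1-u)\}\big].$$

One of these three lower bounds exceeds $4$ when $t\Delta$ is large. ∎
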